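\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\ol}{\overline}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[2]{\left\langle #1\right\rangle_{#2}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\supp}{supp}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Rational curves in K\"ahler laminations]{Rational curves in the leaves of K\"ahler laminations and Levi-flat CR manifolds}
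\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact lamination by K\"ahler manifolds of dimension $n$. We prove the Miyaoka--Mori theorem, with the optimal constant $n+1$, for all directed positive $dd^c$-closed currents of bidimension $(1,1)$ on $M$. In particular, if an ergodic harmonic measure has positive mean scalar curvature, then every leaf in its support is uniruled. For $n=1$ this is a theorem of Connes and Ghys. As an application, on a compact connected Levi-flat CR manifold with a positive CR line bundle, either all leaves are uniruled or all leaves have pseudoeffective canonical bundle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

Producing rational curves from the negativity of the canonical bundle is a basic step in the classification of varieties and of foliations. The central result is due to Miyaoka and Mori \cite{MM}, who built on \cite{Mo}. If $C$ is a curve in a projective $n$-fold $X$ with $K_X\cdot C<0$, and $H$ is ample, then each point of $C$ lies on a rational curve of $H$-degree at most $2n\,(H\cdot C)/(-K_X\cdot C)$. Jovinelly, Lehmann and Riedl \cite{JLR} replaced $2n$ by the optimal factor $n+1$. By \cite{BDPP}, $X$ is uniruled exactly when $K_X$ is not pseudoeffective, and this happens if $X$ has a K\"ahler metric of positive total scalar curvature \cite{HW}. Ou \cite{Ou} extended the criterion of \cite{BDPP} to compact K\"ahler manifolds.

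These proofs rest on reduction to positive characteristic. Arguments which avoid it were found only recently. Du, Guo and Xie \cite{DGX} constructed rational curves on Fano manifolds from holomorphic discs, and \cite{DGG} gives an algebraic proof of the Miyaoka--Mori criterion in characteristic zero. Li, Sun, Wang and Zhou \cite{LSWZ} obtained the uniruledness criterion and a K\"ahler Miyaoka--Mori theorem by minimizing a functional on discs.

For holomorphic foliations of projective or compact K\"ahler manifolds there is a parallel theory, see \cite{Mi,BM,Br,CP}. It works on the ambient variety. A lamination, for instance a Levi-flat CR manifold, has no such variety. Its leaves are in general not compact, their complex structure varies only continuously, and there may be neither a compact curve nor a transverse invariant measure. The substitutes for curves are the harmonic currents, which always exist.

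For leaves of complex dimension one the situation is well understood. Connes \cite{Co} showed that a transverse invariant measure with positive average Euler characteristic must charge spherical leaves. Ghys \cite{Gh} proved the same for the harmonic measures of Garnett \cite{Ga}, see also Candel \cite{Ca}. These arguments are specific to surfaces. Whether negativity of the canonical bundle along a harmonic current forces rational curves in leaves of higher dimension has, to our knowledge, remained open. In this paper we show that it does, with the sharp bound on their area.

We now state the results; precise definitions are in Section \ref{s:prelim}. Let $(M,\omega)$ be a compact K\"ahler lamination with leaves of complex dimension $n$. Let $\rho$ be the leafwise Ricci form, normalized to represent $c_1$, and let $\scal=\tr_\omega\rho$. For $x\in M$ put
\begin{equation}\label{e:a}
\fa(x)=\inf\Big\{\int_C\omega\;;\ \text{$C$ is a rational curve through $x$ in the leaf of $x$}\Big\}\in(0,\infty].
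\end{equation}
By a \emph{harmonic current} we mean a directed positive $dd^c$-closed current $S$ of bidimension $(1,1)$. Its trace measure is denoted by $\|S\|$. The number $S(\rho)$ is its anticanonical degree.

\begin{thm}\label{t:main}
Let $S$ be a harmonic current on a compact K\"ahler lamination $(M,\omega)$ of dimension $n$. Then
\begin{equation}\label{e:main}
S(\rho)\le(n+1)\int_M\frac{d\|S\|}{\fa}\,.
\end{equation}
If $S$ is ergodic and $S(\rho)>0$, then every point of $\supp\|S\|$ lies on a rational curve, contained in its leaf, of area at most $(n+1)S(\omega)/S(\rho)$.
\end{thm}

Equality holds for $M=\PP^n$. If $M$ is a projective manifold and $S$ is an irreducible curve, we recover the bound of \cite{JLR}. Applied to harmonic measures, Theorem \ref{t:main} gives the theorem of Connes and Ghys in all dimensions.

\begin{thm}\label{t:connes}
Let $m$ be a harmonic probability measure on a compact K\"ahler lamination $(M,\omega)$ of dimension $n$. Then
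\[
\int_M\scal\,dm\le n(n+1)\int_M\frac{dm}{\fa}\,.
\]
If $m$ is ergodic and $\int\scal\,dm>0$, then every leaf in $\supp m$ is covered by rational curves of area at most $n(n+1)/\int\scal\,dm$.
\end{thm}

No pointwise sign is imposed on the curvature, and other harmonic measures may have negative mean scalar curvature. Both theorems are deduced from a statement about a single leaf. For $\delta>0$ put $\theta_\delta=\delta\omega-\rho$. A $\theta_\delta$-plurisubharmonic function is the weight of a singular metric on the canonical bundle with curvature at least $-\delta\omega$. We call the canonical bundle of a connected K\"ahler manifold \emph{pseudoeffective} if for every $\delta>0$ there is such a function $u$ with $u\le0$ and $u\not\equiv-\infty$. On a compact manifold this is the usual notion. A manifold is \emph{uniruled} if it is covered by rational curves.

\begin{thm}\label{t:leaf}
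Let $(X,\omega)$ be a connected K\"ahler manifold of dimension $n$ with bounded geometry.
\begin{enumerate}
\item[(i)] If $x\in X$ and $\delta>(n+1)/\fa(x)$, there is a $\theta_\delta$-plurisubharmonic function $u\le0$ on $X$ with $u(x)>-\infty$.
\item[(ii)] $X$ is uniruled if and only if $K_X$ is not pseudoeffective.
\end{enumerate}
\end{thm}

Our last result concerns Levi-flat CR manifolds which carry a closed $2$-form that is K\"ahler on the leaves. This includes Levi-flat hypersurfaces of K\"ahler manifolds and all Levi-flat manifolds with a positive CR line bundle.

\begin{thm}\label{t:levi}
Let $M$ be a compact connected smooth Levi-flat CR manifold, and let $\omega$ be a closed $2$-form on $M$ which restricts to a K\"ahler form on each leaf. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] There is $d>0$ such that every leaf is covered by rational curves of area at most $d$.
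\item[(ii)] Every leaf has pseudoeffective canonical bundle, and $\int\scal\,dm\le0$ for every harmonic measure $m$.
\end{enumerate}
\end{thm}

Let us outline the proofs. For a holomorphic disc $f$ centred at $x$, let $T(f)$ and $R(f)$ be the Nevanlinna characteristics of $\omega$ and $\rho$. Theorem \ref{t:disc} says that $R$ is at most $(n+1)T/\fa(x)$, up to lower order terms. To prove it we maximize a perturbation of $R$ among discs with bounded $T$. If $R$ were too large, the maximizer could be moved a lot near the centre while its boundary hardly moves, and this contradicts maximality. The disc formula for envelopes then gives Theorem \ref{t:leaf}. Finally, the sets where the envelopes equal $-\infty$ cut $S$ into harmonic pieces, and on each piece we can integrate by parts.

The closest earlier work is \cite{LSWZ}. The general scheme of Sections \ref{s:var} and \ref{s:ext} appears there: an extremal disc, a penalty which prevents bubbling, frames which are unitary on the boundary as in Berndtsson--Rosay \cite{BR}, and Forstneri\v c's theorem on graphs \cite{Fo}. We claim no novelty for compact manifolds. What laminations require is an estimate at each individual point of a noncompact leaf, which may well contain rational curves elsewhere, and a way to integrate this estimate against an arbitrary harmonic current.

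Section \ref{s:prelim} contains definitions, compactness facts and examples. Section \ref{s:var} computes second variations of discs, and Section \ref{s:ext} proves the inequality between $R$ and $T$. Theorem \ref{t:leaf} is proved in Section \ref{s:psef}, Theorems \ref{t:main} and \ref{t:connes} in Section \ref{s:cur}, and Theorem \ref{t:levi} in Section \ref{s:levi}.

\section{Preliminaries}\label{s:prelim}

We fix our conventions, define harmonic currents and recall what we need about limits of holomorphic curves. The section ends with examples.

\subsection{Definitions and notations from K\"ahler geometry}
We put $dd^c=\frac{i}{2\pi}\pr\ol\pr$. For a real form $\alpha=\frac{i}{2\pi}\sum\alpha_{j\bar k}dz_j\wedge d\bar z_k$ and a $(1,0)$-vector $v$ we write $\alpha(v)=\sum\alpha_{j\bar k}v_j\bar v_k$. If $\omega$ is a K\"ahler form with coefficients $g_{j\bar k}$, then $|v|^2=\omega(v)$ and $\rho=-dd^c\log\det(g_{j\bar k})$. The area of a holomorphic map $f$ from a Riemann surface is $\int f^*\omega$. A \emph{rational curve} is a nonconstant holomorphic map from $\PP^1$.

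For a smooth closed real $(1,1)$-form $\theta$, a function $u$ is \emph{$\theta$-psh} if $u+q$ is plurisubharmonic whenever $dd^cq=\theta$ locally. We allow $u\equiv-\infty$.

A K\"ahler manifold $X$ has \emph{bounded geometry} if it is complete, has bounded sectional curvature and has positive injectivity radius. We then fix $\kappa\ge1$ such that the bisectional curvature lies in $[-\kappa,\kappa]$ and $-\kappa\omega\le\rho\le\kappa\omega$. The function $\fa$ on $X$ is defined by \eqref{e:a}.

\subsection{Laminations and harmonic currents}
A \emph{compact lamination} of dimension $n$ is a compact metrizable space $M$ covered by flow boxes $B\times\Sigma$. Here $B\subset\C^n$ is a ball and $\Sigma$ is a locally compact metric space. The coordinate changes are locally of the form $(z,t)\mapsto(z'(z,t),t'(t))$, continuous, and holomorphic in $z$. All forms and differential operators are taken along the leaves. A function or form is \emph{smooth} if all its leafwise derivatives exist and are continuous on $M$. A \emph{K\"ahler lamination} is a lamination with a smooth form $\omega$ which is K\"ahler on each leaf. Its leaves have bounded geometry, with uniform constants.

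Let $S$ be a linear form on the continuous real $(1,1)$-forms of $M$ which is nonnegative on semipositive forms. Its trace measure is given by $\int\varphi\,d\|S\|=S(\varphi\omega)$. The coefficients of $S$ are measures dominated by $\|S\|$. So $S$ acts on bounded Borel forms, dominated convergence applies, and $\one_ES$ is defined for every Borel set $E$.

\begin{defn}
We call $S$ a \emph{harmonic current} if $S(dd^c\varphi)=0$ for all smooth functions $\varphi$. A nonzero harmonic current is \emph{ergodic} if $E$ or $M\setminus E$ is $\|S\|$-null whenever $\one_ES$ is harmonic.
\end{defn}

A probability measure $m$ is \emph{harmonic} if $\int\tr_\omega(dd^c\varphi)\,dm=0$ for all smooth $\varphi$. It is \emph{ergodic} if it is extremal among such measures. Harmonic measures exist, and their supports are unions of leaves \cite{Ga,Ca2}.

\subsection{Limits of holomorphic curves}
We write $\Delta_s=\{|z|<s\}\subset\C$ and $\Delta=\Delta_1$. Let $X$ have bounded geometry. We use three standard facts, see \cite[Chapter 4]{MS}, \cite{Si,IS}.

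(F1) \emph{Mean value inequality.} There are $\eps_0,C_0>0$ such that a holomorphic map $f$ from a disc with centre $z$ and radius $r$, of area $a\le\eps_0$, satisfies $|f'(z)|^2\le C_0a/r^2$. In particular $\fa\ge\eps_0$.

(F2) \emph{Monotonicity.} A compact connected holomorphic curve of area at most $a$, whose boundary is empty or has diameter at most $d$, has diameter at most $d+C(1+a)$.

(F3) \emph{Gromov compactness.} Let $f_j$ be holomorphic maps from $\PP^1$ or from a disc, with area at most $a$ and with values in a fixed compact set. A subsequence converges, on $\PP^1$ or on any smaller disc, to a holomorphic map with finitely many trees of rational curves attached, of total area at most $a$. If $z_j\to z$, the limit points of $f_j(z_j)$ lie in the part of the limit over $z$, which is a point or a connected union of rational curves. The K\"ahler structure may depend on $j$ if it converges smoothly.

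\begin{lem}\label{l:equi}
Let $x\in X$, let $0<a<\fa(x)$ and let $U$ be a neighbourhood of $x$. There is $r_0\in(0,1)$ such that $f(\ol\Delta_{r_0})\subset U$ for every holomorphic $f:\Delta\to X$ with $f(0)=x$ and area at most $a$.
\end{lem}

\begin{proof}
Otherwise there are such maps $f_j$ and points $z_j\to0$ with $f_j(z_j)\notin U$. By the Cauchy--Schwarz inequality, some circle $|z|=s_j\in[\frac12,\frac34]$ has an image of length at most $C\sqrt a$. By (F2), the sets $f_j(\Delta_{1/2})$ lie in a fixed compact set. We pass to a limit as in (F3). Its part over $0$ contains $x$ and a limit point of $f_j(z_j)$, which is different from $x$. Hence a rational curve of area at most $a$ passes through $x$, a contradiction.
\end{proof}

\begin{lem}\label{l:lsc}
On a compact K\"ahler lamination, $\fa$ is lower semicontinuous, and the infimum in \eqref{e:a} is attained when it is finite.
\end{lem}

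\begin{proof}
Let $x_j\to x$, and let $C_j$ be rational curves through $x_j$ whose areas tend to $a<\infty$. By the Arzel\`a--Ascoli theorem in flow boxes, a subsequence of the leaves pointed at $x_j$ converges smoothly to a pointed K\"ahler manifold $(Y,y)$. Moreover $Y$ has a holomorphic local isometry to the leaf of $x$ which sends $y$ to $x$. The $C_j$ have bounded diameter by (F2) and area at least $\eps_0$. By (F3), $Y$ contains a rational curve through $y$ of area at most $a$. Its image is such a curve through $x$.
\end{proof}

\subsection{Examples}\label{s:ex}

\noindent\textbf{(i) Compact curves.} An irreducible compact curve $C$ in a leaf defines a harmonic current with $S(\rho)=-K\cdot C$. It is ergodic, since an indicator function which is weakly harmonic on $C_{\rm reg}$ is constant.

\smallskip\noindent\textbf{(ii) Harmonic measures.} A harmonic measure $m$ defines the harmonic current
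\begin{equation}\label{e:Sm}
S(\alpha)=\int_M\tr_\omega\alpha\,dm,\qquad \|S\|=n\,m,\qquad S(\rho)=\int_M\scal\,dm.
\end{equation}
The current $\one_ES$ is harmonic exactly when $\one_Em$ is. So $S$ is ergodic if $m$ is. A transverse invariant measure, multiplied by the leafwise volume, is harmonic.

\smallskip\noindent\textbf{(iii) Holomorphic foliations.} Take a holomorphic foliation of any rank on a K\"ahler manifold, not necessarily compact. Every compact invariant set which avoids the singularities is a K\"ahler lamination.

\smallskip\noindent\textbf{(iv) Levi-flat CR manifolds.} A compact smooth Levi-flat CR manifold is a lamination, by the Newlander--Nirenberg theorem with parameters. Given a positive CR line bundle, extend its leafwise Chern connection to a unitary connection. The first Chern form is then a form $\omega$ as in Theorem \ref{t:levi}.

\section{Variations of holomorphic discs}\label{s:var}

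Throughout this section and the next, $(X,\omega)$ has dimension $n$ and bounded geometry. We attach four functionals to a holomorphic disc. We then show that their second variations, in suitable directions, are controlled by the boundary alone.

\subsection{Four functionals}
Let $\lambda$ be Lebesgue measure on $\Delta$ divided by $\pi$. Let $\av hs$ be the mean of $h$ on the circle $|z|=s$, and put $\ell(s)=\log s^{-2}$. We write $\cP$ for the Poisson integral and
\[
\cG h(z)=\int_\Delta G(z,\zeta)h(\zeta)\,d\lambda(\zeta),\qquad G(z,\zeta)=\log\Big|\frac{1-\bar z\zeta}{z-\zeta}\Big|^2.
\]
The operator $\cG$ maps $L^2(\Delta)$ continuously to $C(\ol\Delta)\cap W^{1,2}_0(\Delta)$, and $(\cG h)_{z\bar z}=-h$. Hence
\begin{equation}\label{e:green}
\cG(c_{z\bar z})=\cP c-c\qquad\text{if $c\in C(\ol\Delta)$ and $c_{z\bar z}\in L^2(\Delta)$}.
\end{equation}
We also have
\begin{equation}\label{e:mean}
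\av{\cG h}s=\int_\Delta\min\{\ell(s),\ell(|\zeta|)\}\,h(\zeta)\,d\lambda(\zeta).
\end{equation}
Let $f:\Delta\to X$ be holomorphic of finite area, and let $e=|f'|^2$, so that $f^*\omega=e\,d\lambda$. We define
\[
A(f)=\int e\,d\lambda,\qquad T(f)=\cG e(0),\qquad R(f)=\cG\big(\rho(f')\big)(0),\qquad D(f)=\int e\,\cG e\,d\lambda.
\]
Note that $|R|\le\kappa T$. The role of $D$ is to prevent concentration of area.

\subsection{Regular discs and their frames}
We call $f$ \emph{regular} if
\begin{equation}\label{e:reg}
\int_{s<|z|<1}e\,d\lambda=O(1-s)\qquad\text{as $s\to1$}.
\end{equation}
Then (F1) gives $|f'(z)|=O((1-|z|)^{-1/2})$. Since $X$ is complete, $f$ extends continuously to $\ol\Delta$.

Let $\cH$ be the algebra of holomorphic functions on $\Delta$ whose derivative lies in the Hardy space $H^2$. These functions are continuous on $\ol\Delta$, and their derivatives lie in $L^4(\Delta)$ by Carleman's inequality.

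Let $f$ be regular. By \cite[Theorem 1.2]{Fo}, the graph of $f$ over $\ol\Delta$ has a neighbourhood in $\C\times X$ which is biholomorphic, over $\C$, to an open subset of a vector bundle. This bundle is trivial, as its base is an open subset of $\C$. So there is a holomorphic map $\Xi(z,y)$ from an open subset of $\C\times\C^n$ to $X$, with $\pr_y\Xi$ invertible, such that
\[
f(z)=\Xi(z,\xi(z)),\qquad z\in\ol\Delta,
\]
where $\xi$ is continuous on $\ol\Delta$ and holomorphic on $\Delta$. We have $|\xi'|\le C(1+|f'|)$, and $\av{|\xi'|^2}s$ increases with $s$. Thus \eqref{e:reg} gives $\xi\in\cH^n$. For $\sigma\in\cH^n$ and small $t\in\C$ put
\begin{equation}\label{e:family}
f_t(z)=\Xi(z,\xi(z)+t\sigma(z)),\qquad v=\pr_tf_t|_{t=0}=\pr_y\Xi(z,\xi)\,\sigma.
\end{equation}
We call such sections $v$ of $f^*TX$ \emph{admissible}. They form a module over $\cH$.

\begin{lem}\label{l:frame}
There are isomorphisms $w(z):\C^n\to T_{f(z)}X$, $z\in\ol\Delta$, which are unitary for $|z|=1$, such that $wp$ is admissible for every $p\in\C^n$. They satisfy
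\begin{equation}\label{e:frame}
\log|\det w(0)|^2=R(f),\qquad |wp|^2\ge\exp(-\kappa\,\cG e)\,|p|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\Gamma$ be the Gram matrix of $\pr_y\Xi(z,\xi(z))$ on the unit circle. It is positive definite and of class $W^{1,2}$. By the theorem of Wiener and Masani \cite{WM}, $\Gamma=B^*B$ almost everywhere, where $B$ and $B^{-1}$ are bounded holomorphic matrix functions on $\Delta$.

We check that $B$ has entries in $\cH$. Let the index $\phi$ denote composition with the rotation by the angle $\phi$, and put $Y=B_\phi B^{-1}$. We have $Y(0)=I$, and $\log\det(\Gamma_\phi\Gamma^{-1})$ has mean zero. Therefore, in the Hilbert--Schmidt norm,
\[
\av{|Y-I|^2}1=\av{\tr(\Gamma_\phi\Gamma^{-1})-n-\log\det(\Gamma_\phi\Gamma^{-1})}1\le C\av{|\Gamma_\phi-\Gamma|^2}1\le C'\phi^2.
\]
So $B_\phi-B=O(\phi)$ in $L^2$ of the circle, which gives $B'\in H^2$. Then also $(B^{-1})'\in H^2$, and we take $w=\pr_y\Xi(z,\xi)B^{-1}$.

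The function $\log|\det w|^2$ vanishes on the circle, and $(\log|\det w|^2)_{z\bar z}=-\rho(f')$. So \eqref{e:green} gives the first formula. For the second let $|p|=1$, and let $\nu$ be the section $u\mapsto\langle w^{-1}u,p\rangle$ of $f^*T^*X$. It is holomorphic and nowhere zero, so $(\log|\nu|^2)_{z\bar z}\ge-\kappa e$. Hence $\log|\nu|^2-\kappa\cG e$ is subharmonic. It vanishes on the circle, so it is nonpositive. We conclude from $1=\nu(wp)\le|\nu|\,|wp|$.
\end{proof}

\subsection{Second variations}
We write $\cL=\pr_t\pr_{\bar t}|_{t=0}$.

\begin{prop}\label{p:var}
Let $f$ be regular. Along the family \eqref{e:family}, the functionals $A,T,R,D$ are smooth in $t$, and $\pr_tT|_{t=0}$ is a complex linear function of $v$. Suppose that
\begin{equation}\label{e:v}
v=\gamma\,wp,\qquad \gamma=\gamma_1z+\gamma_2z^2,\qquad |\gamma_1|^2+|\gamma_2|^2=|p|^2=1.
\end{equation}
Then
\[
\cL T=1,\qquad \cL R\ge-\kappa,\qquad \cL A\le2+2\kappa A(f),\qquad \cL D\le4A(f).
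\]
\end{prop}

\begin{proof}
Put $F(z,t)=f_t(z)$ and
\[
e=|F_z|^2,\qquad b=\langle F_t,F_z\rangle,\qquad c=|F_t|^2.
\]
Since $\xi'$ and $\sigma'$ lie in $L^4(\Delta)$, both $e$ and $\rho(F_z)$ are smooth functions of $t$ with values in $L^2(\Delta)$. This gives the smoothness of the four functionals. As $F^*\omega$ is closed,
\begin{equation}\label{e:closed}
e_t=b_z,\qquad e_{t\bar t}=c_{z\bar z}.
\end{equation}
From now on we evaluate at $t=0$. We get $\pr_tT=\cG(b_z)(0)$, which is linear in $v$.

Let $v$ be as in \eqref{e:v}. Then $c$ is continuous on $\ol\Delta$, it vanishes at $0$, and $c=|\gamma|^2\le2$ on the circle. By \eqref{e:green} and \eqref{e:closed}, $\cL T=\av{|\gamma|^2}1=1$. The same computation for the closed form $\rho$ gives $\cL R=\av{\rho(v)}1\ge-\kappa$.

By \eqref{e:mean}, dominated convergence and \eqref{e:green},
\[
\cL A=\int c_{z\bar z}\,d\lambda=\lim_{s\to1}\frac{\av{\cG(c_{z\bar z})}s}{\ell(s)}=\lim_{s\to1}\frac{1-\av cs}{\ell(s)}\,.
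\]
From \eqref{e:frame} we have $c\ge|\gamma|^2-2\kappa\cG e$. Hence $\av cs\ge s^4-2\kappa\ell(s)A(f)$, and the bound for $\cL A$ follows.

Finally put $\varphi=\cG(e_t)\in W^{1,2}_0(\Delta)$ and $J=\int e_t\ol\varphi\,d\lambda$. Then
\[
\cL D=2\int e\,(\cP c-c)\,d\lambda+2J.
\]
We integrate by parts in $J$, using first $e_t=-\varphi_{z\bar z}$ and then $e_t=b_z$. This gives
\[
J=\int|\varphi_{\bar z}|^2d\lambda=-\int b\,\ol{\varphi_{\bar z}}\,d\lambda.
\]
So $J\le\int|b|^2d\lambda\le\int ec\,d\lambda$, and $\cL D\le2\int e\,\cP c\,d\lambda\le4A(f)$.
\end{proof}

\section{Extremal discs}\label{s:ext}

In this section we prove the following inequality. A \emph{closed disc} is a holomorphic map defined near $\ol\Delta$.

\begin{thm}\label{t:disc}
Let $x\in X$ and $0<a<\fa(x)$. There is a constant $C$ such that every closed disc $g$ in $X$ with $g(0)=x$ satisfies
\[
R(g)\le\frac{n+1}{a}\,T(g)+n\log\big(1+T(g)\big)+C.
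\]
\end{thm}

Choose a holomorphic chart $\psi$ near $x$ such that $d\psi_x$ is an isometry. Choose a compact neighbourhood $U$ of $x$ in its domain on which $|\psi|\le1$, and let $r_0$ be given by Lemma \ref{l:equi}. These choices do not depend on $g$.

Now fix $g$, put $\tau=T(g)$, and assume as we may that $R(g)\ge0$. Let $\cD$ be the set of holomorphic maps $f:\Delta\to X$ with
\[
f(0)=x,\qquad A(f)+D(f)<\infty,\qquad T(f)\le\tau+2.
\]
Define $s_0\in(0,1)$ by $\ell(s_0)=(\tau+2)/a$, and put $r=r_0s_0$. Each $f\in\cD$ has area at most $T(f)/\ell(s_0)\le a$ on $\Delta_{s_0}$. By Lemma \ref{l:equi}, $f(\ol\Delta_r)\subset U$. So we can define
\[
\Psi(f)=\av{|\psi\circ f|^2}r\in[0,1].
\]
Put $\Lambda=\kappa(\tau+2)+3$ and $\beta(y)=\Lambda\max\{y-\tau,0\}^3$. Choose $\eta\in(0,1]$ with $\eta(A(g)+D(g))\le1$, and consider on $\cD$ the functional
\[
\Phi=R+\Psi-\beta(T)-\eta(A+D).
\]
We have $\Phi(g)\ge R(g)-1\ge-1$. If $\Phi(f)\ge\Phi(g)$, then $\beta(T)+\eta(A+D)\le R+2<\Lambda$ at $f$. In that case
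\begin{equation}\label{e:apriori}
T(f)<\tau+1,\qquad \beta'(T(f))\le3\Lambda,\qquad \eta\big(A(f)+D(f)\big)\le\Lambda.
\end{equation}

\begin{lem}\label{l:max}
$\Phi$ attains its maximum on $\cD$, and every maximizer is regular.
\end{lem}

\begin{proof}
Let $f_j$ be a maximizing sequence with $\Phi(f_j)\ge\Phi(g)$. Given $N$, each point of $\Delta$ is the centre of a disc $V$ such that $G\ge N$ on $V\times V$. By \eqref{e:apriori},
\[
N\Big(\int_Vf_j^*\omega\Big)^2\le D(f_j)\le\Lambda/\eta.
\]
For large $N$, (F1) applies on $V$. So the derivatives of the $f_j$ are locally uniformly bounded, and a subsequence converges locally uniformly, with derivatives, to a holomorphic map $f$.

The annulus $s<|z|<1$ contributes at most $\kappa\ell(s)\Lambda/\eta$ to $T(f_j)$ and to $|R(f_j)|$. Hence $T$, $R$ and $\Psi$ pass to the limit. The functionals $A$ and $D$ are lower semicontinuous by Fatou's lemma. So $f$ lies in $\cD$ and is a maximizer.

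Let $f$ be any maximizer and put $f^s(z)=f(sz)$ for $s<1$. The Green function of $\Delta_s$ is at most $G$. Hence $T(f^s)\le T(f)$ and $D(f^s)\le D(f)$, and in particular $f^s\in\cD$. From $\Phi(f^s)\le\Phi(f)$ we obtain
\[
\eta\big(A(f)-A(f^s)\big)\le R(f)-R(f^s)+\Psi(f)-\Psi(f^s).
\]
The first difference on the right is at most $\kappa\ell(s)A(f)$. The second is $O(1-s)$, because $\psi\circ f$ is holomorphic near $\ol\Delta_r$. This proves \eqref{e:reg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:disc}]
Let $f$ be a maximizer and let $w$ be the frame of Lemma \ref{l:frame}. Let $v$ be as in \eqref{e:v}, and suppose in addition that
\begin{equation}\label{e:ker}
\pr_tT|_{t=0}=0.
\end{equation}
We have $f_t(0)=x$ since $\gamma(0)=0$, and $T(f)<\tau+1$. So $f_t\in\cD$ for small $t$, and $\cL\Phi\le0$. By \eqref{e:ker}, $\cL(\beta(T))=\beta'(T)\cL T$. Proposition \ref{p:var} and \eqref{e:apriori} now give
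\begin{equation}\label{e:upper}
\cL\Psi\le\kappa+3\Lambda+\eta\big(2+(2\kappa+4)A(f)\big)\le C_1(1+\tau),
\end{equation}
where $C_1$ depends only on $\kappa$.

On the other hand $\cL\Psi=\av{|\gamma|^2|d\psi(wp)|^2}r$, and $d\psi(wp)$ is holomorphic near $\ol\Delta_r$. By the concavity of the logarithm and the submean inequality,
\begin{equation}\label{e:lower}
\cL\Psi\ge\exp\av{\log|\gamma|^2+\log|d\psi(wp)|^2}r\ge\max\{|\gamma_1|^2r^2,|\gamma_2|^2r^4\}\,|w(0)p|^2.
\end{equation}

Let $\mu_1\ge\dots\ge\mu_n$ be the singular values of $w(0)$, with corresponding orthonormal vectors $p_1,\dots,p_n$. Condition \eqref{e:ker} is one complex linear equation on $v$, and we meet it in two ways. First take $p=p_1$ and solve for $(\gamma_1,\gamma_2)$. Then \eqref{e:upper} and \eqref{e:lower} give
\[
\mu_1^2\le2C_1(1+\tau)\,r^{-4}.
\]
Next, if $n\ge2$, take $\gamma=z$ and solve for $p$ in the span of $p_1$ and $p_2$. Then $|w(0)p|\ge\mu_2$, so
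\[
\mu_j^2\le\mu_2^2\le C_1(1+\tau)\,r^{-2},\qquad j\ge2.
\]
By \eqref{e:frame},
\[
R(f)=\sum_{j=1}^n\log\mu_j^2\le(n+1)\ell(r)+n\log\big(2C_1(1+\tau)\big).
\]
Finally $\ell(r)=(\tau+2)/a+\ell(r_0)$ and $R(g)\le\Phi(g)+1\le\Phi(f)+1\le R(f)+2$. The theorem follows.
\end{proof}

\section{Pseudoeffectivity of the canonical bundle}\label{s:psef}

Here we prove Theorem \ref{t:leaf}. Let $X$ be connected and of bounded geometry. For $\delta>0$ define
\begin{equation}\label{e:u}
u_\delta(x)=\inf\big\{\delta T(g)-R(g)\;;\ g\text{ is a closed disc in $X$ with }g(0)=x\big\}.
\end{equation}
The form $\theta_\delta=(\delta+\kappa)\omega-(\kappa\omega+\rho)$ is a difference of smooth closed semipositive forms. For such forms Magn\'usson extended the disc formula of Poletsky and Rosay. With the obstacle $0$, his result reads as follows.

\begin{thm}[{\cite[Theorem 1.1]{Ma}}]\label{t:env}
The function $u_\delta$ is the largest $\theta_\delta$-psh function on $X$ which is at most $0$. In particular $u_\delta\equiv-\infty$ if there is no other such function.
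\end{thm}

A rational curve $\varphi$ is \emph{free} if $\varphi^*TX$ is globally generated. In that case $\int\varphi^*\rho\ge2$, the deformations of $\varphi$ are unobstructed, and they cover an open set. The next lemma is classical for compact manifolds, cf.\ \cite[Chapters II and IV]{Ko}.

\begin{lem}\label{l:free}
Let $d>0$.
\begin{enumerate}
\item[(i)] If the rational curves of area at most $d$ cover a set which is not Lebesgue null, then one of them is free.
\item[(ii)] If $X$ contains a free rational curve of area $d$, then $X$ is covered by rational curves of area at most $d$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The holomorphic maps $\PP^1\to X$ form a complex space with countable topology. It is a countable union of connected manifolds $Z$, and the area is constant on each of them. By Sard's theorem, for some $Z$ with area in $(0,d]$, the evaluation map $\PP^1\times Z\to X$ is a submersion at some point $(z,\varphi)$. Then $\varphi^*TX$ is generated by global sections at $z$. By Grothendieck's splitting theorem it is globally generated.

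(ii) Consider the Barlet space \cite{Ba} of compact $1$-cycles of $\PP^1\times X$. Let $Y$ be an irreducible component which contains the graphs of the small deformations of the free curve. Each member of $Y$ has degree one over $\PP^1$, so it is a graph plus a cycle contained in fibres $\{z\}\times X$. The members with a nonzero fibre part form a proper analytic subset of $Y$. Hence graphs are dense in $Y$. By (F3), each member projects to a connected union of rational curves in $X$ of total area $d$. By (F2) and Bishop's compactness theorem, the map from the universal family over $Y$ to $X$ is proper. Its image is analytic by Remmert's theorem and contains an open set. So the image is $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:leaf}]
(i) Choose $a<\fa(x)$ with $\delta>(n+1)/a$. By Theorem \ref{t:disc}, the quantities in \eqref{e:u} are bounded below. So $u_\delta(x)>-\infty$, and we take $u=u_\delta$.

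(ii) If $X$ is not uniruled, then $\fa(x)=\infty$ for some $x$, and $K_X$ is pseudoeffective by (i). If $X$ is uniruled, it contains a free rational curve $\varphi$ by Lemma \ref{l:free}. For small $\delta$ we have $\int\varphi^*\theta_\delta<0$. Then every $\theta_\delta$-psh function is $-\infty$ on $\varphi$ and on all its deformations. These cover an open set, so the function is $-\infty$ on $X$.
\end{proof}

\section{Harmonic currents and rational curves}\label{s:cur}

We now prove Theorems \ref{t:main} and \ref{t:connes}. Let $(M,\omega)$ be a compact K\"ahler lamination, and define $u_\delta$ on each leaf by \eqref{e:u}. This function is neither bounded below nor continuous, and $S$ may be singular. We therefore regularize $u_\delta$ along the leaves, and only keep Borel measurability in the transverse direction.

\subsection{Regularization of the envelopes}
Fix $\delta>0$ and write $u=u_\delta$, $\theta=\theta_\delta$. Given $\eps>0$, each point of $M$ lies in a flow box on which there is a real quadratic polynomial $q(z)$ with
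\begin{equation}\label{e:q}
\theta\le dd^cq\le\theta+\eps\omega.
\end{equation}
Then $u+q$ is plurisubharmonic on each plaque.

\begin{lem}\label{l:usc}
The function $u$ is upper semicontinuous on $M$.
\end{lem}

\begin{proof}
Let $u^*\le0$ be the upper semicontinuous regularization of $u$ on $M$, and work in a flow box as in \eqref{e:q}. For a neighbourhood $V$ of $t_0\in\Sigma$, the regularization in $z$ of $\sup_{t\in V}(u(\cdot,t)+q)$ is plurisubharmonic. As $V$ shrinks, these functions decrease to $u^*(\cdot,t_0)+q$. Since $\eps$ is arbitrary, $u^*$ is $\theta$-psh on each leaf. By Theorem \ref{t:env}, $u^*\le u$.
\end{proof}

Let $\mathcal B$ be the algebra of Borel functions on $M$ which are $C^\infty$ on each leaf and whose leafwise derivatives of each order, including order zero, are bounded on $M$. For real $\varphi,\chi\in\mathcal B$ define the form $Q(\varphi,\chi)$ by
\[
dd^c(\varphi\chi)=\varphi\,dd^c\chi+\chi\,dd^c\varphi+2Q(\varphi,\chi).
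\]
It is symmetric and bilinear, and $Q(\varphi,\varphi)\ge0$.

\begin{lem}\label{l:borel}
If $S$ is a harmonic current, then $S(dd^c\varphi)=0$ for all $\varphi\in\mathcal B$.
\end{lem}

\begin{proof}
By a partition of unity we may assume that $\varphi$ has compact support in a flow box $B\times\Sigma$. For $\chi\in C^\infty_0(B)$, the Radon measure $h\mapsto S(h(t)\,dd^c\chi(z))$ on $\Sigma$ vanishes on continuous functions with compact support. So it is zero. Expanding in a Fourier series in $z$ and multiplying by a cut-off function, we write $\varphi=\sum_\nu h_\nu(t)\chi_\nu(z)$. Here the $h_\nu$ are Borel, $\chi_\nu\in C_0^\infty(B)$ and $\sum\sup|h_\nu|\,\|\chi_\nu\|_{C^2}<\infty$. The lemma follows.
\end{proof}

The next lemma adapts the regularization methods of Demailly \cite{De} and B\l ocki--Ko\l odziej \cite{BK} to laminations.

\begin{lem}\label{l:approx}
Let $k\ge1$ and $h=e^{u/k}$. There are functions $\varphi_\eps\in\mathcal B$, $0<\eps<1$, with $0\le\varphi_\eps\le2$, which tend to $h$ pointwise as $\eps\to0$ and satisfy
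\begin{equation}\label{e:approx}
dd^c\varphi_\eps\ge-\tfrac1k\,\varphi_\eps\,\theta-C\eps\,\omega.
\end{equation}
The constant $C$ depends only on a bound for $\theta$.
\end{lem}

\begin{proof}
Fix $\eps$. Cover $M$ by finitely many flow boxes with polynomials $q_\alpha$ as in \eqref{e:q}. Choose smooth $\chi_\alpha\ge0$ with compact support in these boxes and $\sum\chi_\alpha^2=1$. The function $W_\alpha=he^{q_\alpha/k}$ is bounded and upper semicontinuous, and its logarithm is plurisubharmonic on the plaques. For small $s>0$ define, near $\supp\chi_\alpha$,
\[
W_\alpha^s(z,t)=\max_{|z'-z|\le s}W_\alpha(z',t),\qquad h_\alpha=e^{-q_\alpha/k}\,(W_\alpha^s*\varrho_s).
\]
Here $\varrho_s$ is a radial smoothing kernel in $z$, supported in the ball of radius $s$. The function $h_\alpha$ is Borel and has bounded leafwise derivatives. Maxima over balls and convolutions preserve logarithmic plurisubharmonicity. Hence
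\begin{equation}\label{e:halpha}
dd^ch_\alpha\ge-\tfrac1k\,h_\alpha\,dd^cq_\alpha\ge-\tfrac1k\,h_\alpha(\theta+\eps\omega).
\end{equation}

We have $W^s_\alpha\le W_\alpha^s*\varrho_s\le W_\alpha^{2s}$. Moreover $W_\alpha^s$ is a bounded, increasing and convex function of $\log s$. So for each $c>1$ we have $W_\alpha^{cs}-W_\alpha^s\to0$ uniformly as $s\to0$. Let $h^s(x)$ be the supremum of $h$ on the leafwise metric ball of radius $s$ about $x$. Metric balls and coordinate balls are comparable up to a fixed factor, and $q_\alpha$ varies by $O(s)$ on them. It follows that $h_\alpha-h^s\to0$ uniformly on $\supp\chi_\alpha$. Also $h^s$ decreases to $h$ pointwise.

Let $N\ge1/\eps$ be a large number. Then choose $s\le\eps$ such that $|h_\alpha-h^s|\le1/N$ on $\supp\chi_\alpha$ for all $\alpha$, and put
\[
\varphi_\eps=\frac1N\log\sum_\alpha\chi_\alpha^2e^{Nh_\alpha}.
\]
Then $\varphi_\eps\in\mathcal B$, $\varphi_\eps\ge0$ and $|\varphi_\eps-h^s|\le1/N$. This gives the bounds and the pointwise convergence. Put $c_\alpha=e^{N(h_\alpha-\varphi_\eps)}$. On $\supp\chi_\alpha$ we have $c_\alpha\le e^2$, and $\sum c_\alpha\chi_\alpha^2=1$. The convexity of $\log\sum e^{y_\alpha}$ gives
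\[
dd^c\varphi_\eps\ge\sum_\alpha c_\alpha\chi_\alpha^2\,dd^ch_\alpha+\frac2N\sum_\alpha c_\alpha\big(\chi_\alpha\,dd^c\chi_\alpha-Q(\chi_\alpha,\chi_\alpha)\big).
\]
This remains valid at points where some $\chi_\alpha$ vanishes, since $\chi_\alpha^2e^{Nh_\alpha}$ has a minimum there. The last term is at least $-\eps\omega$ if $N$ is large in terms of the $\chi_\alpha$. Now \eqref{e:approx} follows from \eqref{e:halpha} and $|h_\alpha-\varphi_\eps|\le2\eps$.
\end{proof}

\subsection{Decomposition of a harmonic current}
Put $E_\delta=\{u_\delta=-\infty\}$. This is a Borel set by Lemma \ref{l:usc}.

\begin{prop}\label{p:cut}
Let $S$ be a harmonic current and $S'=\one_{M\setminus E_\delta}S$. Then $S'$ and $\one_{E_\delta}S$ are harmonic, and $S'(\rho)\le\delta\,S'(\omega)$.
\end{prop}

\begin{proof}
Let $\varphi=\varphi_\eps$ be as in Lemma \ref{l:approx}. If we let first $\eps\to0$ and then $k\to\infty$, then $\varphi$ tends boundedly and pointwise to $\one_{M\setminus E_\delta}$. By Lemma \ref{l:borel} and \eqref{e:approx},
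\[
S(\varphi\theta)\ge-Ck\eps\,S(\omega).
\]
In the limit we get $S'(\theta)\ge0$, which is the asserted inequality.

By \eqref{e:approx} we have $dd^c\varphi+b\,\omega\ge0$, where $b=C'(1/k+\eps)$. The value of $S$ on this semipositive form is $bS(\omega)$. Hence, for every bounded Borel function $\chi$,
\begin{equation}\label{e:small}
|S(\chi\,dd^c\varphi)|\le2b\,\sup|\chi|\,S(\omega).
\end{equation}
Lemma \ref{l:borel}, applied to $\varphi^2$, gives $S(Q(\varphi,\varphi))=-S(\varphi\,dd^c\varphi)=O(b)$. Now let $\chi$ be smooth. By the Cauchy--Schwarz inequality, $S(Q(\varphi,\chi))=O(\sqrt b)$. Lemma \ref{l:borel}, applied to $\varphi\chi$, and \eqref{e:small} give
\[
S(\varphi\,dd^c\chi)=-S(\chi\,dd^c\varphi)-2S(Q(\varphi,\chi))=O(\sqrt b).
\]
In the limit, $S'(dd^c\chi)=0$. So $S'$ is harmonic, and so is $S-S'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By \eqref{e:u}, the sets $E_\delta$ decrease as $\delta$ increases, and they are empty for $\delta\ge\kappa$. By Theorems \ref{t:leaf} and \ref{t:env},
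\begin{equation}\label{e:E}
\delta\le\frac{n+1}{\fa(x)}\qquad\text{for all $x\in E_\delta$}.
\end{equation}
Fix $\eps>0$. Put $E_0=M$ and $M_j=E_{j\eps}\setminus E_{(j+1)\eps}$ for $j\ge0$. These sets form a finite partition of $M$. By Proposition \ref{p:cut}, the current $\one_{E_{j\eps}}S$ is harmonic. We apply the proposition to this current with $\delta=(j+1)\eps$ and use \eqref{e:E}. We obtain
\[
S(\one_{M_j}\rho)\le(j+1)\eps\,\|S\|(M_j)\le\int_{M_j}\Big(\frac{n+1}{\fa}+\eps\Big)\,d\|S\|.
\]
Summing over $j$ and letting $\eps\to0$ gives \eqref{e:main}.

Suppose that $S$ is ergodic, and let $0<\delta<S(\rho)/S(\omega)$. By Proposition \ref{p:cut}, $E_\delta$ is not $\|S\|$-null and $\one_{E_\delta}S$ is harmonic. So $E_\delta$ has full measure. By \eqref{e:E} and Lemma \ref{l:lsc}, $\fa\le(n+1)/\delta$ on all of $\supp\|S\|$. We let $\delta$ increase to $S(\rho)/S(\omega)$ and recall that the infimum in \eqref{e:a} is attained.
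\end{proof}

\begin{proof}[Proof of Theorem \ref{t:connes}]
Apply Theorem \ref{t:main} to the current \eqref{e:Sm}.
\end{proof}

\section{Uniruledness of Levi-flat CR manifolds}\label{s:levi}

It remains to prove Theorem \ref{t:levi}. Let $M$ and $\omega$ be as in its statement. Since $\omega$ is closed on $M$, the area of a rational curve does not change when the curve moves from leaf to leaf.

\begin{prop}\label{p:stab}
If one leaf contains a free rational curve of area $d$, then every leaf is covered by rational curves of area at most $d$.
\end{prop}

\begin{proof}
Let $W$ be the union of the leaves which contain a free rational curve of area at most $d$. By Lemma \ref{l:free}(ii) it suffices to show that $W=M$. We prove that $W$ is open and closed.

Let $\varphi$ be such a curve. Since $\PP^1$ is compact and simply connected, there is no holonomy along $\varphi$. So $\varphi$ belongs to a smooth family of smooth maps $\varphi_t$ from $\PP^1$ into leaves, $|t|<\eps$, such that $\varphi_0=\varphi$ and $t\mapsto\varphi_t(0)$ is a transversal. The linearized Cauchy--Riemann operator at $\varphi$ is surjective, because $H^1(\PP^1,\varphi^*T^{1,0}M)=0$. By the implicit function theorem, for small $t$ there is a holomorphic map close to $\varphi_t$ in the same leaf. It is homotopic to $\varphi$ in $M$, so it has the same area. It is free, since freeness is an open condition. Thus $W$ is open.

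Let $x_j\in W$ tend to $x$, and take a flow box around $x$. By Lemma \ref{l:free}(ii), $\fa\le d$ on the plaques through the $x_j$. By Lemma \ref{l:lsc}, the plaque through $x$ is covered by rational curves of area at most $d$. Lemma \ref{l:free}(i) gives $x\in W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:levi}]
If some leaf is uniruled, it contains a free rational curve by Lemma \ref{l:free}(i), and (i) holds by Proposition \ref{p:stab}.

Suppose that no leaf is uniruled. By Theorem \ref{t:leaf}, every leaf has pseudoeffective canonical bundle. The harmonic probability measures form a compact convex set, so $\int\scal\,dm$ attains its maximum at an ergodic one. If this maximum were positive, Theorem \ref{t:connes} would give a uniruled leaf. So (ii) holds.

The two cases exclude each other by Theorem \ref{t:leaf}(ii).
\end{proof}

\end{document}
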